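\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\rb}{\bar\rho}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\jb}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Spherical sound waves in a layered gas]
{Global existence of small spherical sound waves
in a gas with periodic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35Q31; Secondary 35L72, 76N10}

\begin{document}

\begin{abstract}
We consider the three--dimensional compressible Euler equations for a
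polytropic gas at rest whose entropy is a smooth periodic function of
the radius. We prove that if the entropy is not constant, then every small
spherically symmetric perturbation stays smooth and small for all time. Thus
Sideris's breakdown theorem fails for states of rest arbitrarily close to a
constant one. No spectral or non--resonance condition is imposed, because
the proof does not rely on decay in time.
\end{abstract}

\maketitle

\section{Introduction}
Let $\gamma>1$. We study the Cauchy problem for the Euler equations of a
polytropic gas in $\R^3$:
\begin{align}
\label{eu1}
& \pa_t\rho+\dv(\rho v)=0,\qquad \rho(\pa_t+v\cdot\nabla)v+\nabla p=0,\\
\label{eu2}
& (\pa_t+v\cdot\nabla)p+\gamma p\dv v=0,\\
\label{eu3}
& (\rho,v,p)(0,x)=(\rho_0,v_0,p_0)(x).
\end{align}
Here $\rho$, $v$ and $p$ are the density, the velocity and the pressure, and
$\log(p\rho^{-\gamma})$ is the entropy. Every positive function $\rho_e(x)$
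and every constant $p_e>0$ give a state of rest $(\rho_e,0,p_e)$. We ask
whether small smooth disturbances of such a state can be guaranteed not to break.

Suppose first that $\rho_e$ is constant outside a ball. Then the answer is
negative. The sound waves violate the null condition, and
Sideris \cite{Si} showed that there are arbitrarily small disturbances,
including spherically symmetric ones, which break down in finite time.
Godin \cite{Go} determined the lifespan of small spherically symmetric
perturbations of a constant state with variable entropy, and
Christodoulou -- Miao \cite{CM} described the shock formation without
symmetry. Global smooth solutions are known for a gas expanding into vacuum
(see for instance Grassin \cite{Gr}). Recently
Abbrescia -- Speck -- Yu \cite{ASY} obtained stable global smooth solutions
near a constant state, for isentropic spherically symmetric data with a
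signed tail of size $1/|x|$. These results do not give a stable state of rest.

Suppose next that the entropy oscillates. Then sound is reflected
repeatedly, and it has long been expected that this can counteract
steepening; see Majda -- Rosales -- Schonbek \cite{MRS} and
Hunter -- Smothers \cite{HS}. In one space dimension, special shock--free
solutions were constructed by Chen -- Young \cite{CY}, and solutions periodic
in space and time by Temple -- Young \cite{TY}. For localized waves in an
unbounded periodic medium, LeVeque -- Yong \cite{LY} and
Ketcheson -- LeVeque \cite{KL} observed numerically that shocks are
suppressed. Simpson -- Weinstein \cite[Question 1]{SW} asked, in nonlinear
optics, whether the dispersion due to a periodic structure is enough to
arrest shock formation. Ketcheson -- Russo \cite{KR} gave asymptotic and
numerical evidence that it is, for plane waves in a gas with periodic entropy.
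We know of no proof of such a statement for an open set of disturbances of a gas.

In this article we prove it for spherical waves, and for every smooth
non--constant periodic profile. The main difficulty is that the linearized
operator has spectral gaps, in general infinitely many. It may have
eigenvalues in the gaps, and the group velocity vanishes at their edges.
So we cannot count on any decay in time. We use two ingredients instead.

The first is a dispersive estimate on a finite time interval
(Theorem \ref{Str}). It shows that the steepening which a wave undergoes while
it crosses the shell $|x|\sim R$ is $O(R^{-\delta})$ for some $\delta>0$, and
this is summable over dyadic $R$. We need only that a few derivatives of
the solution grow at most like a small power of $R$ in $L^2$ of the shell,
uniformly in time. For time frequencies below a small power of $R$, this
follows from conservation of energy.

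The second deals with the higher frequencies. Their local energy is controlled by
the derivative tangent to the outgoing sound cones, corrected to high order
(Theorem \ref{LE}). As in Katayama -- Kubo \cite{KK}, we estimate this
derivative from the equation, by integrating in the incoming direction,
and use no scaling field. Here the integration has to be continued to
infinite distance, where Bragg reflection matters. The reflected
waves occupy such a thin set of wave numbers that conservation of energy
controls them too (Theorem \ref{Inc}). The use of local energy norms together with
spatial decay, in place of time decay, goes back to
Keel -- Smith -- Sogge \cite{KSS}.

The following notions enter the statement.

\begin{definition}
{\rm (i)} A state of rest is {\bf layered} if $\rho_e=\rho_e(|x|)$ is
positive and smooth on $\R^3$, and there is a positive smooth periodic function
$\rho_*$ on $\R$, called the {\bf profile}, such that
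$$
|\pa_r^j(\rho_e-\rho_*)(r)|\le C_jr^{-2}\qquad(r\ge1,\ j\ge0).
$$

\noindent
{\rm (ii)} The data are {\bf spherical} if they are smooth,
$\rho_0$ and $p_0$ depend only on $|x|$, and $v_0=V_0(|x|)x/|x|$.
Their {\bf size of order $s$} is
$$
\ve=\sum_{j\le s}\sup_{x\in\R^3}\jb{x}^4
\bigl|\nabla^j(\rho_0-\rho_e,\,v_0,\,p_0-p_e)(x)\bigr|,
\qquad \jb{x}=\sqrt{1+|x|^2}.
$$
\end{definition}

\begin{theorem}\label{main}
There is an integer $s$ with the following property. Let $(\rho_e,0,p_e)$ be
a layered state of rest whose profile is not constant. Then there are
positive constants $\ve_0$ and $C$ such that, for all spherical data whose
size of order $s$ is $\ve\le\ve_0$, the problem \eqref{eu1}--\eqref{eu3} has
a unique solution in $C^\infty([0,\infty)\times\R^3)$, and
\begin{equation}\label{concl}
\sum_{j\le1}\bigl|\nabla_{t,x}^j(\rho-\rho_e,\,v,\,p-p_e)(t,x)\bigr|
\le C\ve\jb{x}^{-1/2}
\end{equation}
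for all $(t,x)\in[0,\infty)\times\R^3$.
\end{theorem}

The entropy may be perturbed, and no sign condition is imposed.
The theorem applies to $\rho_e=1+\delta\cos|x|$ for every $\delta\in(0,1)$.

The assumption on the profile cannot be dropped. Suppose that $\rho_e$ is
constant for $|x|\ge R_0$. Let $\chi$ be smooth and radial, positive for
$R_0<|x|<R_0+1$ and zero elsewhere. By \cite[Theorem 2]{Si}, the $C^1$
solution with the data $(\rho_e(1+\ve\chi),0,p_e(1+\ve\chi)^\gamma)$ has
finite lifespan for every $\ve>0$. Hence a state of rest which is periodic in
$|x|$ outside a ball is stable in the sense of Theorem \ref{main}
\emph{if and only if} it is not constant there.

Section 2 fixes the reduced equation and the norms, and Section 3 contains
auxiliary lemmas. The three linear estimates mentioned above are
proved in Section 4, and Theorem \ref{main} in Section 5.

\section{Notation}
By scaling we assume that $\gamma p_e=1$ and that $\rho_*$ has period $1$.
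We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on $\gamma$,
$\rho_e$ and the orders of differentiation or decay involved. A constant is
\emph{absolute} if it does not depend on $\gamma$ and $\rho_e$.
We put $\pa=(\pa_t,\pa_r)$ and $\square=\pa_r^2-\rho_*\pa_t^2$.

For a function $f(t,r)$ on $\R\times(0,\infty)$ let $\cD f=(f_t,f_r,f/r)$.
Our unknown is a scalar function $\psi$, with which we associate
$$
U=\cD\psi,\quad u=U/r,\quad g=u_3=\psi/r^2,\quad h=u_2+u_3=3g+rg_r.
$$
For $|u|\le1/100$ we set
$$
a(u)=(1+h)^{\gamma+1}(1+3g)^{-4/3}-1,\qquad b(u)=-\frac{2(1+a(u))}{1+3g},
$$
and we extend $a$ and $b$ to functions in $C_0^\infty(\R^3)$. Given a function
$\zeta(t)$, put $\alpha=\zeta a(u)$ and $\beta=\zeta b(u)u_1$, and consider
\begin{equation}\label{eq}
\psi_{rr}-\frac{2\psi}{r^2}
=\rb(r)\bigl(\psi_{tt}+\alpha\,\pa_tU_1+\beta\,\pa_tU_3\bigr).
\end{equation}
This is a radial wave equation for $g$ in $\R^5$:
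\begin{equation}\label{eq5}
\frac{h_r}{r}=g_{rr}+\frac4rg_r
=\rb\bigl((1+\alpha)g_{tt}+\zeta b(u)g_t^2\bigr).
\end{equation}
A solution is called smooth if $g$ is smooth on $\R\times\R^5$.
The coefficient $\rb$ will be a smooth radial function with
\begin{equation}\label{rb}
\rb\gtrsim1,\qquad|\pa_r^j(\rb-\rho_*)|\lesssim\jb{r}^{-2}\quad(j\le s).
\end{equation}
The Euler equations correspond to $\zeta\equiv1$. In order to work on the whole
time axis we use
$$
\zeta_\tau(t)=\zeta^0(-t)\,\zeta^0(t-\tau)\qquad(\tau\ge0),
$$
where $\zeta^0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,0]$ and to
$0$ on $[1,\infty)$. We put
$$
M_0=\sum_{j\le3}\sup_{t\in\R,\,r>0}|\pa_t^ju(t,r)|.
$$

The letters $\lambda,\mu,\nu,R$ denote dyadic numbers $1,2,4,\dots$.
Let $\hat f(\omega)=\int e^{i\omega t}f(t)\,dt$ and $D=i\pa_t$. Fix an even
smooth $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in
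$[-2,2]$. We set $f_{\le\lambda}=\varphi(D/\lambda)f$, $f_{\le1/2}=0$ and
$f_\lambda=P_\lambda f=f_{\le\lambda}-f_{\le\lambda/2}$.
These projections act in the time variable only.
Numerical subscripts on $U$ and $u$ always denote components.

Let $A_1=(0,1]$ and $A_R=(R/2,R]$ for $R\ge2$. For $0<T\le\infty$ we define
\begin{align*}
\|F\|_{E_R^T}^2&=\sup_{|I|=T}\frac1R\int_I\,
 \sup_{|t'-t|\le R}\|F(t')\|_{L^2(A_R)}^2\,dt,\\
\|F\|_{N_R^T}^2&=\sup_{|I|=T}\frac1R\int_I
 \Bigl(\int_{t-R}^{t+R}\|F(t')\|_{L^2(A_R)}\,dt'\Bigr)^2dt,\\
\|F\|_{K_R}&=\sup_t\int_{t-R}^{t+R}\|F(t')\|_{L^\infty(A_R)}\,dt'.
\end{align*}
Here $I$ runs over intervals, and the measure in $r$ is $dr$. These norms are
monotone in $|F|$ and invariant under time translations. Hence they are stable under
convolution in $t$ with kernels, possibly depending on $r$, which are
dominated by a fixed integrable function. The definitions give
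\begin{align}
\label{n1}
&\|FG\|_{N_R^T}\le\|F\|_{K_R}\|G\|_{E_R^T},\quad
\iint_{\R\times A_R}|FG|\le\|F\|_{N_R^\infty}\|G\|_{E_R^\infty},\\
\label{n2}
&\|F\|_{E_R^{T'}}\le(1+T'/T)^{1/2}\|F\|_{E_R^T},\\
\label{n3}
&\|F\|_{E_R^T}\le(T/R)^{1/2}\sup_t\|F(t)\|_{L^2(A_R)}.
\end{align}
If $R\le T<\infty$ and $\theta$ is a fixed Schwartz function, then also
\begin{equation}\label{n4}
\sup_t\|F(t)\|_{L^2(A_R)}\le\|F\|_{E_R^T},\quad
\|\theta((t-t_0)/T)F\|_{E_R^\infty}\lesssim\|F\|_{E_R^T},
\end{equation}
and the second inequality holds with $N$ in place of $E$.

Theorem \ref{Str} will provide an absolute constant $\kappa\le1/100$ such that
$1/\kappa$ is an integer. To each frequency we attach a distance and a time:
\begin{equation}\label{LT}
L_\lambda=\lambda^{18/\kappa},\qquad T_\lambda=\lambda^{16}L_\lambda.
\end{equation}

\section{Preliminaries}
The first three lemmas are of a standard nature, and their proofs are
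deferred to the appendix. In the first one, a particle is labelled by the radius $r$
which it would occupy if the gas were brought adiabatically to the pressure
$p_e$. Its radius at time $t$ is $(r^3+3r\psi)^{1/3}$.

\begin{lemma}\label{Lag}
Spherical data of small size $\ve$ determine a smooth radial function $\rb$
satisfying \eqref{rb}, and smooth radial initial values $(g,g_t)(0)$ with
\begin{equation}\label{data}
|\pa_r^j(g,g_t)(0,r)|\lesssim\ve\jb{r}^{-3}\qquad(j\le s-1),
\end{equation}
such that the following holds. Any smooth solution of \eqref{eq} for $t\ge0$,
with $\zeta\equiv1$ and these initial values, which satisfies
\begin{equation}\label{goal}
|u|+|\pa u|+|U_3|\lesssim\ve\jb{r}^{-1/2},
\end{equation}
gives a smooth solution of \eqref{eu1}--\eqref{eu3} satisfying \eqref{concl}.
If the data equal $(\rho_e,0,p_e)$ outside a ball, then
$(\psi,\psi_t)(0)=(\mathrm{const}/r,0)$ for large $r$.
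\end{lemma}

\begin{lemma}\label{Loc}
Let $n\ge6$ and $0<\delta_0\le1/100$. Suppose that $s\ge2n+20$, that $\ve$ is
small, and that the data equal $(\rho_e,0,p_e)$ outside some ball.
Let ${\mathcal O}$ be the set of $\tau\ge0$ for which \eqref{eq}, with
$\zeta=\zeta_\tau$ and the initial values of Lemma \ref{Lag}, has a smooth
solution for all $t\in\R$ with $M_0<\delta_0$.

\noindent{\rm (i)} We have $0\in{\mathcal O}$. For $\tau=0$,
$$
M_0+\sum_{j\le n}\sup_t\|\pa_t^jU(t)\|_{L^2}\lesssim\ve,
$$
independently of the ball. All the solutions coincide for $t\le0$.

\noindent{\rm (ii)} The set ${\mathcal O}$ is open in $[0,\infty)$. For every
$j$, the functions $\pa_t^jU\in L^\infty_tL^2_r$ and
$\pa_t^ju\in L^\infty_{t,r}$ depend continuously on $\tau\in{\mathcal O}$.

\noindent{\rm (iii)} The set of $\tau\in{\mathcal O}$ with
$M_0\le\delta_0/2$ is closed in $[0,\infty)$.
\end{lemma}

In the next lemma it is essential that low frequencies enter with an
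arbitrarily high power of $\nu/\lambda$.

\begin{lemma}\label{Com}
Let $c(t,u)$ be smooth, with bounded derivatives of all orders and
$c(t,0)=0$. Let $u=U/r$ be smooth, with bounded time derivatives and
$|u|\le1$. Then for every $n$ and $\lambda\ge16$,
$$
\bigl\|[P_\lambda,c(t,u)]\pa_tU\bigr\|_{N_R^T}\le C\|(u,u_t)\|_{K_R}
\sum_\nu\min(1,\nu/\lambda)^n\|U_\nu\|_{E_R^T},
$$
where $C$ depends only on $n$ and the bounds for $c$.
\end{lemma}

We turn to the periodic operator $H=-\rho_*^{-1}\pa_x^2$, which is
self--adjoint and non--negative in $L^2(\R,\rho_*dx)$. For Floquet theory we
refer to \cite{Ea}. Let ${\mathcal M}(x,y;z)$ be the matrix which maps
$(f,f')(y)$ to $(f,f')(x)$ for solutions of $f''+z^2\rho_*f=0$, and let
$\Delta(z)=\frac12\operatorname{tr}{\mathcal M}(1,0;z)$. Apply Gronwall's
inequality to $|f'|^2+(1+|z|^2\rho_*)|f|^2$ for $|\im z|\le1$, and then
Cauchy's estimate. This gives
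\begin{equation}\label{tr}
|\pa_\omega^j{\mathcal M}(x,y;\omega)|\lesssim\jb{\omega},\quad
|\pa_\omega^j\Delta(\omega)|\lesssim1\qquad(\omega\in\R,\ |x-y|\le1).
\end{equation}
For $\im z>0$ the number $z^2$ is not in the spectrum of $H$, so
$\Delta(z)\notin[-1,1]$. Hence $\Delta=\cos k$ for a function $k$ which is
analytic in the upper half plane and has $\im k>0$. The components of
$\{\omega\in\R:|\Delta(\omega)|<1\}$ are called bands.
The following argument uses the representation of $k$ familiar from
Marchenko -- Ostrovskii \cite{MO} and Korotyaev \cite{Ko}.

\begin{lemma}\label{Qua}
If $\rho_*$ is not constant, then on every band $k$ is real analytic, with
$k'>0$ and $k'''(\omega)\gtrsim\jb{\omega}^{-4}$.
Every band has length $\gtrsim1$.
\end{lemma}

\begin{proof}
The function $\im k$ extends continuously to $\R$, and vanishes on the bands.
By Nevanlinna's theorem,
$$
k(z)=k_0+k_1z+\frac1\pi\int_\R\Bigl(\frac1{y-z}-\frac y{1+y^2}\Bigr)\im k(y)\,dy
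$$
with $k_0\in\R$ and $k_1\ge0$. Suppose that $\im k$ vanishes on $\R$. Then
$\Delta(z)=\cos k_1z$, since $\Delta(0)=1$. On the other hand,
\begin{align*}
\Delta(\omega)&=1-\frac{\omega^2}2\int_0^1\rho_*\,dx+O(\omega^4)&&(\omega\to0),\\
\Delta(\omega)&=\cos\Bigl(\omega\int_0^1\sqrt{\rho_*}\,dx\Bigr)+O(\omega^{-1})
&&(\omega\to\infty).
\end{align*}
Thus $\int_0^1\rho_*=(\int_0^1\sqrt{\rho_*})^2$, and $\rho_*$ is constant.
So $\im k$ is positive on some interval. On the bands we therefore have $k'>0$ and
$$
k'''(\omega)=\frac6\pi\int_\R\frac{\im k(y)}{(y-\omega)^4}\,dy\gtrsim\jb{\omega}^{-4}.
$$
On a bounded band $\Delta$ consequently takes all values in $(-1,1)$, and the
last assertion follows from \eqref{tr}.
\end{proof}

Finally we record the WKB expansion. Its order $\ell\ge18/\kappa$ is an
absolute constant, fixed in \eqref{par} below, and we assume $s\ge\ell+2$.

\begin{lemma}\label{WKB}
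Let $q=\rb$ or $q=\rho_*$. There is a symbol
$\sigma(r,\omega)=\sum_{j=-1}^{\ell}\sigma_j(r)\omega^{-j}$, where
$\sigma_{-1}=\sqrt q$ and $\sigma_j$ is a universal polynomial in
$q^{\pm1/2},q',\dots,q^{(j+1)}$, such that for $|\omega|\ge1$
\begin{equation}\label{ric}
i\sigma_r-\sigma^2+\omega^2q=O(|\omega|^{-\ell}),\qquad
(\re\sigma)_r=2\re\sigma\im\sigma+O(|\omega|^{-\ell}).
\end{equation}
\end{lemma}

\begin{proof}
Define $\sigma_{j+1}$ for $-1\le j<\ell$ by
$2\sqrt q\,\sigma_{j+1}=i\sigma_j'-\sum_{l=0}^{j}\sigma_l\sigma_{j-l}$.
This gives the first relation. The second is its imaginary part.
\end{proof}

We write $\sigma$ for the symbol of $\rb$, and $\sigma_*$ for that of $\rho_*$.

\section{Basic estimates}
All the estimates in this section are linear. Theorem \ref{Str} concerns
the periodic equation on the line. Theorems \ref{LE} and \ref{Inc} concern
waves of one high frequency on the half line.

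Sharp dispersive estimates in periodic media require a delicate analysis near
the band edges; see Cuccagna \cite{Cu}. We can afford to cut the edges out.
For $0<\eta\le1$ let
$$
\Pi_\eta=\pi_\eta(\sqrt H),\qquad
\pi_\eta(\omega)=\varphi(\eta\omega)\,
(1-\varphi)\bigl(\eta^{-2}(1-\Delta(\omega)^2)_+\bigr).
$$

\begin{lemma}\label{Ker}
There are an absolute constant $C_0$ and a constant $c_0>0$ with the following
property. The kernel $K(t,x,y)$ of $e^{it\sqrt H}H^{j/2}\Pi_\eta^{\,l}$, where
$j\in\{-1,0,1\}$ and $l\in\{1,2\}$, satisfies
\begin{align}
\label{k1}
|K|&\lesssim\eta^{-C_0}|t|^{-1/3},\\
\label{k2}
|K|+|\pa_xK|&\lesssim\eta^{-C_0}|t|^{-4}\quad\text{if }|x-y|\le c_0\eta|t|.
\end{align}
Moreover,
\begin{equation}\label{k3}
\|(1-\Pi_\eta)f\|_{L^\infty}\lesssim\eta^{1/2}\|f\|_{H^2},\quad
\|(1-\Pi_\eta)f\|_{H^1}\lesssim\eta^{1/2}\|f\|_{W^{3,1}}.
\end{equation}
\end{lemma}

\begin{proof}
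The projections onto the eigenspaces of ${\mathcal M}(y+1,y;z)$ for the
eigenvalues $e^{\pm ik}$ are
$Q_\pm=\pm({\mathcal M}(y+1,y;z)-e^{\mp ik})/(2i\sin k)$.
Let ${\mathcal G}$ be the kernel of $(H-z^2)^{-1}$ with respect to
$\rho_*dy$, and let $d$ be the integer part of $|x-y|$.
Since $({\mathcal G},{\mathcal G}_x)$ decays at $\pm\infty$ and jumps by
$(0,-1)$ at $x=y$, we have
$$
\binom{{\mathcal G}}{{\mathcal G}_x}
=\mp e^{idk}{\mathcal M}(x\mp d,y;z)\,Q_\pm\binom01
\qquad\text{for }\pm(x-y)>0.
$$
By Stone's formula, the spectral density of $\sqrt H$ on the bands is
$\frac2\pi\omega\im{\mathcal G}(x,y;\omega+i0)$. For $\omega\ge0$ in the support of
$\pi_\eta$ we have $|\sin k|\ge\eta$ and
$\eta^2\lesssim\omega\le2/\eta$. Also $k'=-\Delta'/\sin k=O(1/\eta)$ there,
and by \eqref{tr} each higher derivative of $k$ is bounded by a fixed power of $1/\eta$.
Thus $K$ and $\pa_xK$ are sums of $O(1/\eta)$ integrals
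$$
\int e^{i(t\omega\pm dk(\omega))}A(\omega)\,d\omega,
$$
where $A$ is compactly supported in one band, and each derivative of $A$ is
bounded by a fixed power of $1/\eta$. These powers are absolute.

If $|x-y|\le c_0\eta|t|$ with $c_0$ small, then the derivative of the phase is at
least $|t|/2$ in modulus, and four integrations by parts give \eqref{k2}.
With the trivial bound, this gives \eqref{k1} in this case.
Otherwise $1+d\ge c_0\eta|t|$, and by Lemma \ref{Qua} the third derivative of
the phase is $\gtrsim d\eta^4$ in modulus. Van der Corput's lemma
\cite[p.~334]{St} bounds each integral by
$C(d\eta^4)^{-1/3}\|A'\|_{L^1}$. Using the trivial bound if $d=0$, we obtain \eqref{k1}.

On the Bloch fibre $f(x+1)=e^{i\xi}f(x)$, every eigenvalue $\omega^2$ of $H$
satisfies $\Delta(\omega)=\cos\xi$. Hence $\Delta(\sqrt H)$ is the Fourier
multiplier $\cos\xi$, and
$$
1-\Pi_\eta=B_\eta+(1-B_\eta)\bigl(1-\varphi(\eta\sqrt H)\bigr),
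$$
where $B_\eta$ is the Fourier multiplier $\varphi(\eta^{-2}\sin^2\xi)$.
The function $\jb{\xi}^{-1}\varphi(\eta^{-2}\sin^2\xi)$ has $L^2$ norm
$O(\eta^{1/2})$, which gives \eqref{k3} for the first term. The second term,
applied to $f$, has $H^1$ norm $O(\eta\|f\|_{H^2})$.
\end{proof}

\begin{theorem}\label{Str}
There is an absolute constant $\kappa\in(0,1/100]$, with $1/\kappa$ an
integer, such that every solution of $\square w=0$ on $\R\times\R$ satisfies
$$
\int_0^S\|(\pa w,\pa^2w)(t)\|_{L^\infty}\,dt\lesssim S^{1-16\kappa}\|\pa w(0)\|_{H^3}
\qquad(S\ge1).
$$
\end{theorem}

\begin{proof}
By \eqref{k1} with $l=2$ and the $TT^*$ argument,
$e^{it\sqrt H}\Pi_\eta$ maps $L^2$ to $L^2([0,S];L^\infty)$ with norm
$\lesssim\eta^{-C_0/2}S^{1/3}$. Put $\delta=1/(6C_0+6)$ and
$\eta=S^{-2\delta}$. With \eqref{k3} we get
$$
\int_0^S\|e^{\pm it\sqrt H}f\|_{L^\infty}dt
\lesssim(\eta^{-C_0/2}S^{5/6}+\eta^{1/2}S)\|f\|_{H^2}
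\lesssim S^{1-\delta}\|f\|_{H^2}.
$$
This bounds $w_t$, $w_{tt}$ and $w_{rr}=\rho_*w_{tt}$.
Conservation of energy for the functions $\pa_t^jw$ gives
$\|\pa w(t)\|_{H^3}\lesssim\|\pa w(0)\|_{H^3}$. For the two remaining terms we use
$$
\|w_r\|_{L^\infty}\lesssim\|w_r\|_{L^2}^{2/3}\|w_{rr}\|_{L^\infty}^{1/3},\qquad
\|w_{tr}\|_{L^\infty}\lesssim\|w_t\|_{L^\infty}^{1/2}\|w_t\|_{H^3}^{1/2}
$$
and H\"older's inequality. Any $\kappa\le\delta/48$ of the required form will do.
\end{proof}

For the rest of this section $\lambda$ is large, $L=L_\lambda$ and
$T=T_\lambda$. We say that a real smooth function $f$ on $\R\times(0,\infty)$ is a
\emph{$\lambda$--wave of size $m$} if
\begin{itemize}
\item its time spectrum lies in $\lambda/2\le|\omega|\le2\lambda$;
\item $r^{-1}\cD f$ and $f_{rr}$ are bounded when $r$ is bounded;
\item $\sup_t\|\cD f(t)\|_{L^2}\le m$.
\end{itemize}
Then also $\|f(t)\|_{L^2}+\|f(t)\|_{L^\infty}\lesssim m$.
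We measure the incoming part of $f$ at $r=L$ by
$$
Z_*(t)=\bigl(\pa_r-i\sigma_*(L,D)\bigr)f(t,L),\qquad
\cZ[f]=\sup_{|I|=T}\|Z_*\|_{L^2(I)}.
$$
To leading order $Z_*$ is the tangential derivative $f_r+\sqrt{\rho_*}f_t$.

\begin{theorem}\label{LE}
There are positive constants $\alpha_0$ and $\lambda_0$ with the following
property. Let $\lambda\ge\lambda_0$, and let $f$ be a $\lambda$--wave of size $m$ with
$$
f_{rr}-2r^{-2}f-\rb(1+\alpha)f_{tt}=F,
$$
where $\alpha$ is real and smooth, $|\alpha|\le\alpha_0$, and $\pa\alpha$ is
bounded. Put $e_R=\|\cD f\|_{E_R^T}+\lambda^{-8}m$ and
$$
\Sigma=\sum_{R\le L}\bigl(\|F\|_{N_R^T}\,e_R+\|(\alpha,\pa\alpha)\|_{K_R}\,e_R^2\bigr).
$$
Then $e_R^2\lesssim\cZ[f]^2+\lambda^{-16}m^2+\Sigma$ for all $R\le L/2$.
\end{theorem}

\begin{proof}
Fix a real Schwartz function $\theta$, with spectrum in $[-1,1]$ and
$\theta\ge1$ on $[-2,2]$. For $t_0\in\R$ put $\theta_T=\theta((t-t_0)/T)$,
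$w=\theta_Tf$ and $W=\cD w$. Then
\begin{equation}\label{weq}
w_{rr}-2r^{-2}w-\rb(1+\alpha)w_{tt}=\tilde F,\qquad
\|\tilde F-\theta_TF\|_{L^2_{t,r}}\lesssim T^{-1/2}m.
\end{equation}
By \eqref{n3} and \eqref{n4}, for $R\le L$,
\begin{equation}\label{Wf}
\|W-\theta_T\cD f\|_{E_R^\infty}\lesssim T^{-1/2}m,\qquad
\|W\|_{E_R^\infty}\lesssim e_R.
\end{equation}
Let $W^*=|W|+\lambda\jb{\lambda t}^{-2}*|W|$, with convolution in $t$.
The spectrum of $w$ lies in $\lambda/4\le|\omega|\le4\lambda$. So a symbol of
order $j$ in $\omega$, applied to $W$, gives a function which is $O(\lambda^jW^*)$. Put
\begin{align*}
d(r)&=\int\bigl(|\tilde F|+(|\alpha|+|\pa\alpha|)W^*\bigr)W^*\,dt,&
\cE&=\int_0^Ld(r)\,dr,\\
e(r)&=\int(w_t^2+w_r^2)\,dt,&
Y^2&=\max_{R\le L}\frac1R\iint_{\R\times A_R}|W|^2.
\end{align*}
Since $(L/T)^{1/2}=\lambda^{-8}$, it follows from \eqref{n1}, \eqref{n4},
\eqref{weq} and \eqref{Wf} that
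\begin{equation}\label{Err}
\cE\lesssim\Sigma+\lambda^{-8}mY.
\end{equation}
We now regard $r$ as the evolution variable.

\emph{Step 1: the flux.} The function $Q(r)=\int w_rw_t\,dt$ vanishes at
$r=0$, and $Q'=\int(\tilde Fw_t-\frac12\rb\alpha_tw_t^2)\,dt$.
Hence $|Q(r)|\lesssim\cE$ for $r\le L$.

\emph{Step 2: the incoming part.} Choose $r_1\in(0,1]$, $r_1\gtrsim1$, so that
$(r\rb)'\ge\rb/2$ on $[0,r_1]$, and let $r_1\le r\le L$. Put
$$
Z=w_r-i\sigma(r,D)w,\quad \Lambda=\frac{\omega}{\re\sigma},\quad
\cI(r)=\bigl(\Lambda(r,D)Z,Z\bigr)_{L^2(dt)}.
$$
By \eqref{ric} and \eqref{weq},
\begin{gather*}
\hat Z_r=-i\sigma\hat Z+\hat G+O(\lambda^{-\ell})\hat w,\qquad
G=\tilde F+2r^{-2}w+\rb\alpha w_{tt},\\
\Lambda_r=-2\Lambda\im\sigma+O(\lambda^{-\ell}).
\end{gather*}
The terms containing $\im\sigma$ cancel in $\cI'$, so that
$$
\cI'=2\re(\Lambda Z,G)+O(\lambda^{-\ell}e).
$$
We have $\Lambda Z=\rb^{-1/2}w_r+w_t+O(\lambda^{-1}W^*)$ and
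$w_{tt}=O(\lambda W^*)$. Integrating by parts in $t$, we find
\begin{align*}
2\re(\Lambda Z,\rb\alpha w_{tt})
&=2\int(\sqrt{\rb}\,w_r+\rb w_t)\alpha w_{tt}\,dt+O(d)\\
&=-\frac d{dr}\int\sqrt{\rb}\,\alpha w_t^2\,dt+O(d).
\end{align*}
Thus $\tilde\cI=\cI+\int\sqrt{\rb}\,\alpha w_t^2\,dt$ satisfies
$|\tilde\cI'|\lesssim d+(\lambda^{-\ell}+r^{-2})e$. On the other hand,
$$
\cI=\rb^{-1/2}\int(w_r^2+\rb w_t^2)\,dt+2Q+O(e/\lambda).
$$
If $\lambda_0$ is large and $\alpha_0$ is small, Step 1 therefore shows that
$e+\cE$, $\cI+\cE$ and $|\tilde\cI|+\cE$ are comparable.
Since $L\le\lambda^\ell$, Gronwall's inequality gives
\begin{equation}\label{side}
\sup_{r_1\le r\le L}e(r)\lesssim\cI(L)+\cE.
\end{equation}
At $r=L$ we have
$$
Z-\theta_TZ_*=-i[\sigma(L,D),\theta_T]f-i\theta_T(\sigma-\sigma_*)(L,D)f.
$$
Cut off to $|\omega|\sim\lambda$, the operator $\sigma(L,D)$ has a kernel which is
$O(\lambda^2\jb{\lambda t}^{-6})$. So the commutator term is
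$O(mT^{-1}\jb{(t-t_0)/T}^{-2})$. The other term is
$O(m\lambda L^{-2}|\theta_T|)$ by \eqref{rb}. Hence
\begin{equation}\label{IL}
\cI(L)\lesssim\cZ[f]^2+\lambda^{-16}m^2.
\end{equation}

\emph{Step 3: the origin.} For $r\le r_1$, \eqref{weq} gives
\begin{multline*}
\frac d{dr}\int r\Bigl(w_r^2+\rb(1+\alpha)w_t^2-\frac{2w^2}{r^2}\Bigr)dt\\
=\int\Bigl(w_r^2+(r\rb)'(1+\alpha)w_t^2+\frac{2w^2}{r^2}\Bigr)dt+O(d).
\end{multline*}
Therefore $\int_0^{r_1}\!\int|W|^2\,dt\,dr\lesssim e(r_1)+\cE$. For $r\ge r_1$ we
have $\int|W|^2dt\lesssim e(r)$. By \eqref{side}, $Y^2\lesssim\cI(L)+\cE$.
Now \eqref{Err} and \eqref{IL} yield
\begin{equation}\label{YE}
Y^2+\cE\lesssim\cZ[f]^2+\lambda^{-16}m^2+\Sigma.
\end{equation}

\emph{Step 4: the local energy.} Let $R\le L/2$, and let $\tilde A_R$ be the
union of $A_R$ and its neighbours. Take $\chi:(0,\infty)\to[0,1]$, equal to $1$ on $A_R$
and to $0$ off $\tilde A_R$, with $|\chi'|\lesssim1/R$. Then
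$E(t)=\int\chi\,(\rb(1+\alpha)w_t^2+w_r^2+2w^2/r^2)\,dr$ satisfies
$$
|E'(t)|+R^{-1}E(t)\lesssim
\int_{\tilde A_R}\bigl(R^{-1}|W|^2+|\tilde F||W|+|\alpha_t||W|^2\bigr)dr.
$$
Since $\sup_{|t'-t|\le R}E(t')\le\int_{t-R}^{t+R}(|E'|+R^{-1}E)\,dt'$, we obtain
$\|W\|_{E_R^\infty}^2\lesssim Y^2+\cE$. As $t_0$ is arbitrary, \eqref{Wf} and
\eqref{YE} prove the theorem.
\end{proof}

\begin{theorem}\label{Inc}
Let $\lambda$ be large, and let $f$ be a $\lambda$--wave of size $m$. Suppose that
\begin{align}
\label{i1}
&\|\square f\|_{L^2(I\times A_R)}\le mR^{-1/2-2\kappa}
\quad\text{whenever }|I|=R\ge2L,\\
\label{i2}
&\limsup_{t\to-\infty}\|\cD f(t)\|_{L^2}\le mT^{-3}.
\end{align}
Then $\cZ[f]\lesssim m\lambda^{-9}$.
\end{theorem}

\begin{proof}
Put $\eta=T^{-6}$ and $S=T^B$. We fix the absolute constant $B$, and then
$\ell$, so large that
\begin{equation}\label{par}
\eta^{-C_0}T^2S^{-2}\le T^{-1},\quad
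\eta^{-1}T^2(\eta S)^{-2\kappa}\le T^{-1},\quad S^3\le\lambda^\ell.
\end{equation}
In particular $\eta S\ge T^2$. For a function $\Theta$ put
$$
{\mathcal B}[\Theta](t)=\int_L^\infty(\rho_*f_t\Theta_t+f_r\Theta_r)\,dr.
$$
Then
\begin{equation}\label{pair}
\frac d{dt}{\mathcal B}[\Theta]=-(f_r\Theta_t+f_t\Theta_r)(t,L)
-\int_L^\infty(\Theta_t\,\square f+f_t\,\square\Theta)\,dr.
\end{equation}
By \eqref{i1} and the trace inequality, on every time interval $I$ of length one
\begin{equation}\label{trace}
\|\square f\|_{L^2(I\times(L,\infty))}\lesssim m,\qquad
\|\pa f(\cdot,L)\|_{L^2(I)}\lesssim\lambda m.
\end{equation}
Let $\vartheta\in C_0^\infty((t_0-T,t_0))$ with $\|\vartheta\|_{L^2}=1$.
We have to estimate $\int Z_*\vartheta\,dt$. We do so by following an
incoming test wave backward in time.

\emph{Step 1: the test wave.} Let
$\tilde\varphi(\omega)=\varphi(\omega/2\lambda)-\varphi(4\omega/\lambda)$,
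which equals $1$ on the spectrum of $f$. For $r\in\R$ with
$|r-L|\le\lambda^\ell$ define
$$
\Phi(t,r)=\frac1{2\pi}\iint
\exp\Bigl(i\omega(t-t')+i\int_L^r\sigma_*(r',\omega)\,dr'\Bigr)
\frac{\tilde\varphi(\omega)}{i\omega}\,\vartheta(t')\,dt'\,d\omega.
$$
Parseval's identity and an integration by parts give
\begin{equation}\label{dual}
\int Z_*\vartheta\,dt=\int(f_r\Phi_t+f_t\Phi_r)(t,L)\,dt.
\end{equation}
By \eqref{ric}, $2\im\sigma_*=\pa_r\log|\re\sigma_*|+O(\lambda^{-\ell})$, so
the exponential is bounded. Hence
\begin{equation}\label{Phi}
\|\Phi_t(\cdot,r)\|_{L^2}\lesssim1,\quad
|\pa^j\Phi|\lesssim\lambda^j,\quad|\square\Phi|\lesssim\lambda^{-\ell}.
\end{equation}
Put $y=y(r)=\int_L^r\sqrt{\rho_*}\,dr'$ and
$$
\Omega=\{(t,r):|t-t_0+y|\le2T+|y|/2\}.
$$
The first $\omega$--derivative of the phase is $t-t'+y+O(|y|\lambda^{-2})$, and
the higher ones are $O(|y|)$. Outside $\Omega$ the first derivative is
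$\gtrsim T+|t-t_0|+|y|$ in modulus. Integration by parts gives, for all $j$ and $n$,
\begin{equation}\label{out}
|\pa^j\Phi|\lesssim(T+|t-t_0|+|y|)^{-n}\quad\text{outside }\Omega.
\end{equation}
In $\Omega$ we have $|y|\le2|t-t_0|+4T$ and $|t-t_0|\le2T+2|y|$.

\emph{Step 2: the times $|t-t_0|\le S$.} Let $\Theta=\varphi(y/6S)\Phi$.
For these times the cut--off equals $1$ on $\Omega$. So \eqref{par},
\eqref{Phi} and \eqref{out} give
\begin{equation}\label{app}
\int_{t_0-S}^{t_0+S}\|\square\Theta(t)\|_{L^2(\R)}\,dt\lesssim T^{-1}.
\end{equation}
We integrate \eqref{pair} from $t_1=t_0-S$ to $t_0+S$. The following terms
come from the complement of $\Omega$: the term ${\mathcal B}[\Theta](t_0+S)$,
the part $|t-t_0|>S$ of \eqref{dual}, and the integral of $\Theta_t\square f$
outside $\Omega$. By \eqref{trace} and \eqref{out} they are $O(m/T)$.
For $R\ge2L$, the set $\Omega\cap(\R\times A_R)$ lies in a time interval of length $O(T+R)$.
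So \eqref{i1} and \eqref{Phi} give
$$
\iint_{\Omega\cap\{r>L\}}|\Theta_t\,\square f|
\lesssim\sum_{R\ge2L}mR^{-2\kappa}(1+T/R)^{1/2}
\lesssim m\lambda^8L^{-2\kappa}\le m\lambda^{-9}.
$$
Consequently
\begin{equation}\label{red}
\int Z_*\vartheta\,dt={\mathcal B}[\Theta](t_1)+O(m\lambda^{-9}).
\end{equation}

\emph{Step 3: removal of the band edges.} Let $\Psi^0$ solve
$\square\Psi^0=0$ on the whole line, with the data
$\varphi(y/6T)(\Phi,\Phi_t)$ at $t=t_0$. These data are supported in
$|r|\lesssim T$, and their $W^{3,1}$ norms are $O(\lambda^4T)=O(T^2)$.
Put $\Psi=\Pi_\eta\Psi^0$. By the energy inequality, \eqref{out}, \eqref{app}
and \eqref{k3},
$$
\|\pa(\Theta-\Psi^0)(t_1)\|_{L^2}\lesssim T^{-1},\qquad
\|\pa(\Psi^0-\Psi)(t_1)\|_{L^2}\lesssim\eta^{1/2}T^2=T^{-1}.
$$
Since $f$ has size $m$, we may replace $\Theta$ by $\Psi$ in \eqref{red}.

\emph{Step 4: the times $t\le t_1$.} We have $\square\Psi=0$ and
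$\|\pa\Psi(t)\|_{L^2}\lesssim T^2$. By \eqref{k2},
$$
|\pa\Psi(t,r)|\lesssim\eta^{-C_0}T^2(t_0-t)^{-4}
\quad\text{if }t\le t_1\text{ and }|r|\le c_0\eta(t_0-t)/2.
$$
This region contains the half line $r=L$, $t\le t_1$. We integrate \eqref{pair}
for $\Psi$ from $t_2$ to $t_1$ and let $t_2\to-\infty$. By \eqref{i2},
$\limsup|{\mathcal B}[\Psi](t_2)|\lesssim m/T$. By \eqref{trace}, the
boundary term and the integral over the above region are
$O(m\eta^{-C_0}T^2S^{-2})$. The remaining region meets $\R\times A_R$ only if
$R\gtrsim\eta S$, and then in a time interval of length $O(R/\eta)$.
By \eqref{i1} its contribution is
$$
\lesssim\sum_{R\gtrsim\eta S}\eta^{-1}mR^{-2\kappa}T^2
\lesssim m\eta^{-1}T^2(\eta S)^{-2\kappa}.
$$
In view of \eqref{par}, ${\mathcal B}[\Psi](t_1)=O(m/T)$. The theorem follows.
\end{proof}

\section{Proof of Theorem \ref{main}}
It is enough to treat data which equal $(\rho_e,0,p_e)$ outside a ball, with
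constants independent of the ball. Indeed, multiplying the perturbation by
$\varphi(|x|/j)$ increases its size at most by a fixed factor. By \eqref{concl} the
resulting solutions have uniformly bounded propagation speeds. By local
uniqueness they agree on any given compact set once $j$ is large.
Local uniqueness also gives the uniqueness in the theorem.

Let $n=3(16+18/\kappa)$, so that $\lambda^n=T_\lambda^3$, and let
$s=\max(2n+20,\ell+2)$. Fix $\delta_0\le1/100$ so that $|u|\le\delta_0$ implies
$|a(u)|\le\alpha_0$. For $\tau$ in the set ${\mathcal O}$ of Lemma \ref{Loc} we put
$$
M_1=\sup_{\lambda,R}\lambda^8R^{-\kappa}\|U_\lambda\|_{E_R^{T_\lambda}},
\qquad\ve_1=M_1+\ve.
$$
By \eqref{n3}, $M_1$ is a seminorm of $U$ dominated by
$\sum_{j\le n}\sup_t\|\pa_t^jU(t)\|_{L^2}$. So it is continuous in $\tau$, and it is
$O(\ve)$ for $\tau=0$. We shall find constants $\ve_*\in(0,1]$ and $C_*$,
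independent of $\tau$, such that
\begin{equation}\label{boot}
\tau\in{\mathcal O},\quad\ve_1\le\ve_*\quad\Longrightarrow\quad M_0+M_1\le C_*\ve.
\end{equation}
Suppose that this is done, and let $\ve$ be small. By Lemma \ref{Loc}, the set of
$\tau\in{\mathcal O}$ with $M_0+M_1\le C_*\ve$ contains $0$ and is open and
closed, so it is $[0,\infty)$. Since $\zeta_\tau=1$ on $[0,\tau]$, we obtain a
solution for $\zeta\equiv1$ and all $t\ge0$. It satisfies \eqref{goal} by
\eqref{U3} and \eqref{pt} below, and Lemma \ref{Lag} gives the theorem.

From now on $\tau\in{\mathcal O}$ and $\ve_1\le1$.

\subsection{Estimate of the energy}
Define ${\mathcal W}$ by ${\mathcal W}(0)=0$ and
${\mathcal W}'(h)=(1-(1+h)^{-\gamma})/\gamma$. Where $\zeta=1$, \eqref{eq5} gives
$$
\pa_t\Bigl(\frac{\rb\,\psi_t^2}{2(1+3g)^{4/3}}+r^2{\mathcal W}(h)\Bigr)
=\pa_r\bigl(r\psi_t{\mathcal W}'(h)\bigr).
$$
The integral of this density is comparable to $\|U(t)\|_{L^2}^2$, because
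${\mathcal W}(h)$ is comparable to $h^2$ and
$\int r^2h^2\,dr=\int(\psi_r^2+2\psi^2/r^2)\,dr$. For every $\zeta$ we also have
$$
\frac d{dt}\int\Bigl(\rb(1+\alpha)\psi_t^2+\psi_r^2+\frac{2\psi^2}{r^2}\Bigr)dr
=\int\rb\,(\alpha_t-2\zeta bg_t)\psi_t^2\,dr.
$$
We use the first identity on $[0,\tau]$ and the second one elsewhere. Outside
$[0,\tau]$ its right--hand side is $O(\|U\|_{L^2}^2)$, and vanishes except
on two intervals of length one. By \eqref{data} we conclude that
\begin{equation}\label{en}
\sup_{t\in\R}\|U(t)\|_{L^2}\lesssim\ve.
\end{equation}
Since $|\psi|\le r^{1/2}\|\psi_r\|_{L^2}$, this implies
\begin{equation}\label{U3}
|U_3|\lesssim\ve r^{-1/2}.
\end{equation}
It also shows that $\psi_\lambda$ is a $\lambda$--wave of size $O(\ve)$ for $\lambda\ge2$.

\subsection{Pointwise estimates}
We have $\|U_\lambda(t)\|_{L^2(A_R)}\lesssim\ve_1\lambda^{-8}R^\kappa$ for all
$t$, $\lambda$ and $R$. For $R\le T_\lambda$ this follows from \eqref{n4}. For
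$R>T_\lambda$ it follows from \eqref{en}, since $R^\kappa\ge\lambda^8$.
Summing over $\lambda$, we get
\begin{equation}\label{tder}
\|\pa_t^jU(t)\|_{L^2(A_R)}\lesssim\ve_1R^\kappa\qquad(j\le7).
\end{equation}

Let $r\ge1$. The equation \eqref{eq} and the relations
$\pa_rU_1=\pa_tU_2$, $\pa_rU_3=(U_2-U_3)/r$ form a system
$$
\pa_rU=\Gamma(t,r,u)\,\pa_tU+r^{-1}\Gamma_0U
$$
with a constant matrix $\Gamma_0$. The function $u$ satisfies the same system
with $\Gamma_0-1$ in place of $\Gamma_0$. Since $M_0\le1$, induction on the
number of $r$--derivatives shows first that $\pa^ju$ is bounded for $j\le3$,
and then that $|\pa^jU|\lesssim\sum_{l\le4}|\pa_t^lU|$ for $j\le4$.
By \eqref{tder} and Sobolev's inequality, for $R\ge2$,
\begin{equation}\label{far}
\sum_{j\le4}\|\pa^jU(t)\|_{L^2(A_R)}
+R\sum_{j\le3}\|\pa^ju(t)\|_{L^\infty(A_R)}\lesssim\ve_1R^\kappa.
\end{equation}

Let $r\le1$ and $j\le4$. By \eqref{eq5}, $r^{-1}\pa_t^jh_r$ is a sum of bounded
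multiples of non--empty products of factors $\pa_t^l(g,h)$, whose orders add up
to at most $6$. At most one factor has $l\ge4$, and the others are
bounded. Since $r(g,h)=(U_3,U_2+U_3)$, \eqref{tder} gives
$\|\pa_t^jh_r\|_{L^2(0,1)}\lesssim\ve_1$. It also gives
$\|\pa_t^jh\|_{L^2(1/2,1)}\lesssim\ve_1$. Hence $|\pa_t^jh|\lesssim\ve_1$.
The formula $g(t,r)=\int_0^1h(t,\theta r)\theta^2d\theta$ gives the same bound
for $\pa_t^jg$, and then, with \eqref{eq5}, for $h_r$ and $g_r$. Finally
$u=(rg_t,h-g,g)$ and $(rg_t)_r=h_t-2g_t$. Altogether,
\begin{equation}\label{pt}
M_0\lesssim\ve_1,\qquad|u|+|\pa u|\lesssim\ve_1\jb{r}^{\kappa-1}.
\end{equation}

\subsection{The gain from dispersion}
We claim that
\begin{equation}\label{K}
\|(u,\pa u)\|_{K_R}\lesssim\ve_1R^{-7\kappa}.
\end{equation}
For $R\le4$ this follows from \eqref{pt}. Let $R\ge8$. For $u_3$ it follows
from \eqref{U3}, \eqref{pt} and $|\pa u_3|\lesssim|u|/r$. For $u_1$ and $u_2$ we
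add up dispersive estimates over short time intervals, as in
Bahouri -- Chemin \cite{BC}. Let $w=\chi(r/R)\psi$, where
$\chi\in C_0^\infty((1/4,2))$ equals $1$ on $[1/2,1]$. We have
\begin{equation}\label{box}
\square\psi=2r^{-2}\psi+(\rb-\rho_*)\psi_{tt}+\rb(\alpha\,\pa_tU_1+\beta\,\pa_tU_3).
\end{equation}
So \eqref{rb} and \eqref{far} give
$$
\|\pa w(t)\|_{H^3}\lesssim\ve_1R^\kappa,\qquad
\|\square w(t)\|_{H^2}\lesssim\ve_1R^{2\kappa-1}.
$$
On an interval $I$ of length $R^{1/2}$, let $w^0$ be the solution of
$\square w^0=0$ which has the same data as $w$ at the left endpoint. By Duhamel's formula,
$\|\pa(w-w^0)\|_{H^2}\lesssim\ve_1R^{2\kappa-1/2}$ on $I$. By the equation,
$\pa_t^2(w-w^0)$ obeys the same bound in $H^1$. Theorem \ref{Str} now yields
$$
\frac1{|I|}\int_I\|(\pa w,\pa^2w)\|_{L^\infty}\,dt
\lesssim\ve_1(R^{\kappa-8\kappa}+R^{2\kappa-1/2})\lesssim\ve_1R^{-7\kappa}.
$$
Since $(u_1,u_2)=r^{-1}\pa w$ on $A_R$, summation over such intervals proves \eqref{K}.

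\subsection{Estimate of the incoming waves}
Let $\lambda$ be large and $|I|=R\ge2$. By \eqref{far} and \eqref{K}, the square of the
$L^2(I\times A_R)$ norm of the last term of \eqref{box} is
$$
\lesssim\sup_{\R\times A_R}|u|\ \|u\|_{K_R}\,\sup_t\|\pa_tU(t)\|_{L^2(A_R)}^2
\lesssim\ve_1^4R^{-1-4\kappa}.
$$
This bound is uniform in $I$, so it persists when $P_\lambda$ is applied.
The terms $2r^{-2}\psi_\lambda$ and $(\rb-\rho_*)\pa_t^2\psi_\lambda$ have norm
$O(\ve_1R^{\kappa-3/2})$ by \eqref{en} and \eqref{tder}. Thus $\psi_\lambda$
satisfies \eqref{i1} with $m=C\ve_1$.

For $t\le0$ our solution coincides with the one for $\tau=0$. By \eqref{en},
the difference of the two functions $U_\lambda(t)$ tends to zero in $L^2$ as
$t\to-\infty$. Lemma \ref{Loc} (i) therefore gives
$\limsup_{t\to-\infty}\|U_\lambda(t)\|_{L^2}\lesssim\ve\lambda^{-n}$, which is
\eqref{i2}. By Theorem \ref{Inc},
\begin{equation}\label{Z}
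\cZ[\psi_\lambda]\lesssim\ve_1\lambda^{-9}.
\end{equation}

\subsection{Estimate of the local energy}
Let $\lambda$ be large, $L=L_\lambda$ and $T=T_\lambda$. We apply $P_\lambda$
to \eqref{eq}, and note that $\beta\,\pa_tP_\lambda U_3=\zeta bg_tP_\lambda U_1$.
We find that $f=\psi_\lambda$ solves the equation of Theorem \ref{LE} with
$$
F=\rb\bigl([P_\lambda,\alpha]\pa_tU_1+[P_\lambda,\beta]\pa_tU_3
+\zeta bg_tP_\lambda U_1\bigr).
$$
By Lemma \ref{Com}, \eqref{n1}, \eqref{n2} and \eqref{K},
\begin{align*}
\|F\|_{N_R^T}&\lesssim\ve_1R^{-7\kappa}\sum_\nu\min(1,\nu/\lambda)^n
(1+T_\lambda/T_\nu)^{1/2}\,\ve_1\nu^{-8}R^\kappa\\
&\lesssim\ve_1^2\lambda^{-8}R^{-6\kappa}.
\end{align*}
Here we used $T_\lambda/T_\nu=(\lambda/\nu)^{n/3}$ and $5n/6>8$. We also have
$e_R\lesssim\ve_1\lambda^{-8}R^\kappa$ and
$\|(\alpha,\pa\alpha)\|_{K_R}\lesssim\ve_1R^{-7\kappa}$. Hence
$$
\Sigma\lesssim\ve_1^3\lambda^{-16}\sum_RR^{-5\kappa}\lesssim\ve_1^3\lambda^{-16}.
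$$
Theorem \ref{LE} and \eqref{Z} give
$$
\lambda^8\|U_\lambda\|_{E_R^T}\lesssim\ve+\lambda^{-1}\ve_1+\ve_1^{3/2}\qquad(R\le L/2).
$$
For $R\ge L$, \eqref{n3}, \eqref{LT} and \eqref{en} give
$\|U_\lambda\|_{E_R^T}\lesssim\lambda^8\ve\le\ve\lambda^{-8}R^\kappa$.
We use these two bounds for $\lambda\ge\lambda_1$, and \eqref{n3} with
\eqref{en} for $\lambda<\lambda_1$. For every large $\lambda_1$ we obtain
$$
M_1\le C(\lambda_1)\,\ve+C\lambda_1^{-1}\ve_1+C\ve_1^{3/2},
$$
where $C$ does not depend on $\lambda_1$. Choose $\lambda_1$ and $\ve_*$ so that
$C\lambda_1^{-1}+C\ve_*^{1/2}\le1/2$. Then $\ve_1\le\ve_*$ implies
$M_1\lesssim\ve$, and $M_0\lesssim\ve$ by \eqref{pt}. This proves
\eqref{boot}, and with it Theorem \ref{main}. \qed

\subsection{Concluding remark}
That $\rho_*$ is not constant was used only through Lemma \ref{Qua}. For a constant
profile the left--hand side of \eqref{K} does not decay in $R$, and the
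sum $\Sigma$ diverges logarithmically. The proof also needs the factor $1/r$ of
three--dimensional spreading and the smoothness of the profile. It does not
cover the plane waves of \cite{KR}, discontinuous layers, or perturbations
without symmetry, which generate vorticity.

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{Lag}]
Define $X_0(r)$ and $\rb(r)$ by
$$
r^3=3\int_0^{X_0}\Bigl(\frac{p_0(y)}{p_e}\Bigr)^{1/\gamma}y^2\,dy,\qquad
\rb=\rho_0(X_0)\Bigl(\frac{p_0(X_0)}{p_e}\Bigr)^{-1/\gamma},
$$
and put
$$
g(0)=\frac13\Bigl(\frac{X_0^3}{r^3}-1\Bigr),\qquad
g_t(0)=\frac{X_0^2V_0(X_0)}{r^3}.
$$
We have $(r/X_0)^3=3\int_0^1(p_0(\theta X_0)/p_e)^{1/\gamma}\theta^2d\theta$,
so $X_0/r$ is a smooth even function. For $r\ge1$, the function $X_0^3-r^3$ and its derivatives
up to order $s$ are $O(\ve)$. It is eventually constant if the perturbation has
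compact support. These facts give \eqref{data} and the last assertion. They also give
$|\pa_r^j(\rb-\rho_e)|\lesssim\ve\jb{r}^{-2}$ for $j\le s$, and hence \eqref{rb}.

Given a solution $\psi$, put $X=r(1+3g)^{1/3}$. The radial map $r\mapsto X$ is
a smooth diffeomorphism of $\R^3$, with Jacobian $J=X^2X_r/r^2=1+h$. At the radius
$X$ we set $\rho=\rb/J$ and $p=p_eJ^{-\gamma}$, and we let the radial velocity be $X_t$.
Then the conservation of mass, \eqref{eu2} and \eqref{eu3} hold. The momentum
equation reads $\rb X_{tt}=(X/r)^2J^{-\gamma-1}J_r$. Since
$r^3g_{tt}=X^2X_{tt}+2XX_t^2$, it is equivalent to
$$
g_{tt}=\frac{(1+3g)^{4/3}}{\rb\,(1+h)^{\gamma+1}}\,\frac{h_r}r+\frac{2g_t^2}{1+3g},
$$
which is \eqref{eq5} with $\zeta\equiv1$. Finally, $X_t=u_1(1+3g)^{-2/3}$,
$|X_t/X|\lesssim|g_t|$, $|X_r-1|\lesssim|u|$ and $|X-r|\lesssim|U_3|$.
So \eqref{goal} and the chain rule give \eqref{concl}.
\end{proof}

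\begin{proof}[Proof of Lemma \ref{Loc}]
We use the local theory of quasilinear symmetric hyperbolic systems
(\cite{Ka}, \cite[Chapter 2]{Ma}), applied to the unknown and its first
derivatives. It gives the following facts. Smooth solutions exist locally,
are unique, and propagate at finite speed. They depend continuously on
parameters in every Sobolev norm. Small data give a solution of comparable
size for $|t|\le1$. On a bounded time interval, all Sobolev norms are controlled
as long as the equation stays uniformly hyperbolic and the unknown is bounded in $C^2$.

The function $\mathrm{const}/r$ solves \eqref{eq} for every $\zeta$. So on a
bounded time interval $\psi$ is static outside a bounded set, and this theory
applies to \eqref{eq5} in $\R^5$. For $t\le-1$ and $t\ge\tau+1$ the equation is
linear, and it conserves $\int(\rb\psi_t^2+\psi_r^2+2\psi^2/r^2)\,dr$ and the
same quantity for each $\pa_t^j\psi$. There we also have
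\begin{equation}\label{sob}
\|u(t)\|_{L^\infty}\lesssim\sum_{j\le3}\|\pa_t^jU(t)\|_{L^2}.
\end{equation}
Indeed, $h_r=\rb\,\pa_t^2U_3$ and $rh=U_2+U_3$ bound $h$ and $h_t$, and hence
$g$ and $g_t$. Moreover $u_1=rg_t$ and $|u_1|\le r^{-1/2}\|\pa_tU_2\|_{L^2}$.
All the assertions are thus reduced to a bounded time interval, and (ii) follows.

For (i) we apply the small data result to $g$ on a fixed ball of $\R^5$, and
to $\psi$ in one dimension for $r\ge1$. We patch the two by finite speed of propagation.
By \eqref{data} the Sobolev norms of order $n+5$ of both sets of data are
$O(\ve)$, independently of the support.

For (iii), note that a bound for $M_0$ gives, by \eqref{eq5}, a bound for
$G=g_{rr}+4g_r/r$ and for $G_t$. Since
$g_r/r=\int_0^1G(t,\theta r)\theta^4d\theta$, the function $g$ is bounded in
$C^2$ on bounded subsets of $\R\times\R^5$. Along a convergent sequence of
parameters $\tau$ the solutions are therefore bounded in every local Sobolev
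norm, and we can pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Com}]
We write $c$ for $c(t,u(t,r))$, drop the indices $R$ and $T$, and put
$k_*=\|(u,u_t)\|_K$. Then $\|\pa_tc\|_K\lesssim k_*$, and so
$\|c_\mu\|_K\lesssim k_*/\mu$ for $\mu\ge2$. Following Meyer \cite{Me}, we write
$$
rc=\sum_\nu m^\nu\cdot U_\nu,\qquad
m^\nu=\int_0^1(\nabla_uc)(t,u_{\le\nu/2}+\theta u_\nu)\,d\theta.
$$
We have $|\pa_t^jm^\nu|\lesssim\nu^j$, and hence
$\|\pa_t^j(m^\nu\cdot U_\nu)\|_E\lesssim\nu^j\|U_\nu\|_E$. It follows that
\begin{equation}\label{mey}
\|rc_\mu\|_E\lesssim\sum_\nu\min(1,\nu/\mu)^n\|U_\nu\|_E.
\end{equation}

Now split $c=c_{\le\lambda/16}+\sum_{\mu\ge\lambda/8}c_\mu$. Only the $U_\nu$
with $\lambda/4\le\nu\le4\lambda$ contribute to
$[P_\lambda,c_{\le\lambda/16}]\pa_tU$. By the mean value theorem in the kernel
of the commutator and \eqref{n1}, each of them contributes
$O(\lambda^{-1}k_*\nu\|U_\nu\|_E)$ to the $N$ norm. Next,
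$$
\sum_{\mu\ge\lambda/8}\|c_\mu\pa_tU_\lambda\|_N\lesssim k_*\|U_\lambda\|_E.
$$
It remains to consider $P_\lambda(c_\mu\pa_tU)$. For
$\lambda/8\le\mu\le16\lambda$ we write $c_\mu\pa_tU=(rc_\mu)u_t$ and use
\eqref{n1} and \eqref{mey}. For $\mu>16\lambda$ only the $U_\nu$ with
$\mu/4\le\nu\le4\mu$ contribute, and each contributes $O(k_*\|U_\nu\|_E)$.
Summation proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASY} L.~Abbrescia, J.~Speck and D.~Yu,
Two global stability theorems for small-data 3D compressible Euler solutions,
arXiv:2609.08158.
\bibitem{BC} H.~Bahouri and J.-Y.~Chemin,
\'Equations d'ondes quasilin\'eaires et estimations de Strichartz,
Amer. J. Math. {\bf 121} (1999), 1337--1377.
\bibitem{CY} G.~Chen and R.~Young,
Shock-free solutions of the compressible Euler equations, arXiv:1204.0460.
\bibitem{CM} D.~Christodoulou and S.~Miao,
{\it Compressible Flow and Euler's Equations}, International Press, 2014.
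\bibitem{Cu} S.~Cuccagna,
On dispersion for Klein Gordon equation with periodic potential in 1D,
arXiv:0711.4190.
\bibitem{Ea} M.~S.~P.~Eastham,
{\it The Spectral Theory of Periodic Differential Equations},
Scottish Academic Press, 1973.
\bibitem{Go} P.~Godin,
The lifespan of a class of smooth spherically symmetric solutions of the
compressible Euler equations with variable entropy in three space dimensions,
Arch. Ration. Mech. Anal. {\bf 177} (2005), 479--511.
\bibitem{Gr} M.~Grassin,
Global smooth solutions to Euler equations for a perfect gas,
Indiana Univ. Math. J. {\bf 47} (1998), 1397--1432.
\bibitem{HS} J.~K.~Hunter and E.~B.~Smothers,
On the resonant reflection of weak, nonlinear sound waves off an entropy wave,
arXiv:1810.11913.
\bibitem{KK} S.~Katayama and H.~Kubo,
An elementary proof of global existence for nonlinear wave equations in an
exterior domain, arXiv preprint, 2007.
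\bibitem{Ka} T.~Kato,
The Cauchy problem for quasi-linear symmetric hyperbolic systems,
Arch. Ration. Mech. Anal. {\bf 58} (1975), 181--205.
\bibitem{KSS} M.~Keel, H.~Smith and C.~D.~Sogge,
Almost global existence for some semilinear wave equations,
J. Anal. Math. {\bf 87} (2002), 265--279.
\bibitem{KL} D.~I.~Ketcheson and R.~J.~LeVeque,
Shock dynamics in layered periodic media, arXiv:1105.2892.
\bibitem{KR} D.~I.~Ketcheson and G.~Russo,
Solitary wave formation in the compressible Euler equations, arXiv:2412.11086.
\bibitem{Ko} E.~Korotyaev,
The propagation of the waves in periodic media at large time,
Asymptot. Anal. {\bf 15} (1997), 1--24.
\bibitem{LY} R.~J.~LeVeque and D.~H.~Yong,
Solitary waves in layered nonlinear media,
SIAM J. Appl. Math. {\bf 63} (2003), 1539--1560.
\bibitem{Ma} A.~Majda,
{\it Compressible Fluid Flow and Systems of Conservation Laws in Several Space
Variables}, Springer, 1984.
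\bibitem{MRS} A.~Majda, R.~Rosales and M.~Schonbek,
A canonical system of integrodifferential equations arising in resonant
nonlinear acoustics, Stud. Appl. Math. {\bf 79} (1988), 205--262.
\bibitem{MO} V.~A.~Marchenko and I.~V.~Ostrovskii,
A characterization of the spectrum of the Hill operator,
Mat. Sb. {\bf 97} (1975), 540--606.
\bibitem{Me} Y.~Meyer,
Remarques sur un th\'eor\`eme de J.-M.~Bony,
Rend. Circ. Mat. Palermo (2), suppl. 1 (1981), 1--20.
\bibitem{Si} T.~C.~Sideris,
Formation of singularities in three-dimensional compressible fluids,
Comm. Math. Phys. {\bf 101} (1985), 475--485.
\bibitem{SW} G.~Simpson and M.~I.~Weinstein,
Coherent structures and carrier shocks in the nonlinear periodic Maxwell
equations, arXiv:1009.3675.
\bibitem{St} E.~M.~Stein, {\it Harmonic Analysis},
Princeton University Press, 1993.
\bibitem{TY} B.~Temple and R.~Young,
The nonlinear theory of sound, arXiv:2305.15623.
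\end{thebibliography}

\end{document}
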